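# Total divergence for strongly dissipative Hénon maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that there is $\varepsilon>0$ such that a quadratic Hénon map with Jacobian $0<|b|<\varepsilon$ is linearizable at a fixed point with an eigenvalue $e^{2\pi i\alpha}$, $\alpha$ irrational, if and only if $\alpha$ is a Bruno number. No parameter is excluded, and $\varepsilon$ does not depend on $\alpha$. The same condition decides the existence of Siegel disks for an open set of holomorphic maps in every dimension. We also show that the mother hedgehog of the quadratic polynomial survives in these Hénon maps, and that all their Siegel disks of bounded type are bounded by Jordan curves.*

## 1) Introduction.

This article is about exceptional parameters in small divisor problems in several variables. Its main result can be put as follows:

**A strongly dissipative quadratic Hénon map is never exceptional. When Bruno's condition fails, its linearization diverges.**

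Pérez-Marco proved in [PM] that, in a polynomial family with fixed non-resonant linear part, the linearization either always converges or diverges outside a set of zero capacity. This does not decide the question for any given map, and the exceptional set changes with the arithmetic. Whether that set is empty is left open in [PM], even for cubic polynomials.

In one variable the answer is now known. Yoccoz [Yo] had shown that the quadratic polynomial is linearizable only for Bruno numbers. Dudko, Luo and Zhang [DLZ], using a reduction of Buff, Chéritat and Roesch [BCR], have recently extended this to all polynomials. They mention dissipative Hénon maps as a case where the same characterization is expected, though with less certainty. Hénon maps have no critical point and no straightening theorem, so the one-dimensional proofs do not apply.

Two lines of work in dimension two are close to ours. Firsova, Lyubich, Radu and Tanase [FLRT], [LRT] constructed local hedgehogs for semi-neutral germs and related them quasiconformally to germs in one variable. Their construction does not tell whether the germ is linearizable. Gaidashev, Radu and Yampolsky [GRY] proved, using computer-assisted renormalization, that the golden mean Siegel disk of a strongly dissipative Hénon map is bounded by a Jordan curve.

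**Linearization.**

Let $\alpha$ be irrational, with convergents $p_l/q_l$. It is a Bruno number if $\sum q_l^{-1}\log q_{l+1}<\infty$. Put $\lambda=e^{2\pi i\alpha}$, $P_\alpha(z)=\lambda z+z^2$ and
$$F_\alpha(z_1,\dots,z_n)=(P_\alpha(z_1),z_1,\dots,z_{n-1}).$$
A map $F$ fixing $0$ *has a Siegel disk* if there is a holomorphic germ $h:(\mathbb C,0)\to(\mathbb C^n,0)$ with $h'(0)\ne0$ and $F(h(\zeta))=h(\lambda\zeta)$.

**Theorem 1.** *For every $n\ge2$ there are $\rho_n,\varepsilon_n>0$ with the following property. Let $\alpha$ be any irrational number. Let $F$ be holomorphic on the ball of radius $\rho_n$ in $\mathbb C^n$, with $\|F-F_\alpha\|\le\varepsilon_n$. Assume that $F(0)=0$ and that $D_0F$ is invertible and has the eigenvalue $\lambda$.*

*Then $F$ has a Siegel disk if and only if $\alpha$ is a Bruno number. In particular $F$ is not linearizable when $\alpha$ is not a Bruno number.*

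**Corollary 1.** *There is $\varepsilon>0$ with the following property. Let*
$$H(x,y)=(x^2+a-by,\,x),\qquad 0<|b|<\varepsilon,$$
*have a fixed point with an eigenvalue $e^{2\pi i\alpha}$, $\alpha$ irrational. Then $H$ is linearizable at this point if and only if $\alpha$ is a Bruno number.*

The next statement complements Corollary 5 of [PM].

**Corollary 2.** *Let $A\in GL_n(\mathbb C)$ have distinct eigenvalues. Assume that one of them is $e^{2\pi i\alpha}$, with $\alpha$ irrational and not Bruno, and that the others are small enough in terms of $n$. Then, for every $d\geq 2$, the non-linearizable maps have non-empty interior in the space of polynomial maps $Az+O(z^2)$ of degree at most $d$.*

**Remarks:**

1) The sufficiency of Bruno's condition is classical ([Br], [Pos]). The new part is its necessity.

2) We do not compute $\varepsilon$, and we do not reach the whole dissipative range $|b|<1$.

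**Hedgehogs and boundaries of Siegel disks.**

Call a number *noble* if its partial quotients are eventually equal to $1$. Following [DL] and [DLZ], a *mother hedgehog* of $P_\alpha$ is a Hausdorff limit of the closed Siegel disks of $P_{\alpha_j}$, for noble numbers $\alpha_j\to\alpha$. It is an invariant continuum containing the fixed point and the critical orbit.

**Theorem 2.** *Let $F$ be as in Theorem 1, and injective. For every mother hedgehog $\Lambda$ of $P_\alpha$ there is a topological embedding $\Gamma:\Lambda\to\mathbb C^n$ with $\Gamma(0)=0$ and $F\circ\Gamma=\Gamma\circ P_\alpha$.*

**Corollary 3.** *Let $H$ be as in Corollary 1, with $\alpha$ of bounded type. The parametrization $h$ of its Siegel disk extends to a topological embedding of its closed disk of convergence. This embedding is not Lipschitz.*

This extends the theorem of [GRY] to all numbers of bounded type, with the same $\varepsilon$ for all of them.

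**The method.**

We regard the orbits of $F$ as solutions of a scalar recurrence with a small delayed term. A Newton scheme removes the delay near the closed Siegel disk of the quadratic polynomial. The scheme needs polynomial bounds for long orbits near this disk (Proposition 6). It also needs the disk to persist under perturbations defined only in a thin neighborhood of it (Proposition 7). Both must be uniform in $\alpha$.

The uniformity comes from the a priori bounds of Dudko and Lyubich [DL]. For Proposition 6 we also use the real bounds of Herman and Świątek ([Sw], [Pe]), and the argument of Yoccoz's lemma on almost parabolic maps (see [FM]). Proposition 7 uses Thurston's pull-back and its action on quadratic differentials [DH]. Pull-backs by locally defined maps appear in [LSS]. Our estimate is modeled on the area argument for the Poincaré series with exponent $2$ (see [Mc]).

## 2) Proof of theorem 1.

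Until subsection f), $\alpha$ is noble. We conjugate $P_\alpha$ by a translation to $f(z)=z^2+v$. The fixed point becomes $\xi=\lambda/2$. Let $Z$ be the Siegel disk and $\Lambda=\overline Z\subset\overline D(0,2)$. By [Do], $\Lambda$ is a closed Jordan disk, $0\in\partial\Lambda$, and $f|_\Lambda$ is conjugate to a rotation. Negative iterates of points of $\Lambda$ are taken in $\Lambda$. We put $c_j=f^j(0)$ for $j\in\mathbb Z$.

The letters $C,c,\theta$ denote positive absolute constants, which may change from line to line. **They never depend on $\alpha$.** The same holds for the constants implicit in $\asymp$ and in the word "uniformly".

### a) Green functions and the bound of Dudko and Lyubich.

Let $E\subset D(0,3)$ be a closed Jordan disk of diameter at least $1/4$. Let $G_E$ be its Green function, extended by $0$ on $E$, and let $W_r(E)=\{G_E<r\}$. Let $\Phi_E:\mathbb H/2\pi\mathbb Z\to\mathbb C\setminus E$ be a conformal isomorphism, so that $G_E(\Phi_E(x+iy))=y$. We call $w=x+iy$ the *external coordinate*. For $x$ in the circle, $|x|$ is the distance to $0$.

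Koebe's theorem and the maximum principle give, with $d_H$ the Hausdorff distance and $y$ bounded,
$$|G_E(z)-G_E(z')|\le C|z-z'|^{1/2},\quad |G_E-G_{E'}|\le C\,d_H(E,E')^{1/2},\quad cy\le|\Phi_E'|\le C/y.\tag1$$
Thus a holomorphic function bounded by $\eta$ on $W_r(E)$ is $C\eta r^{-2}$-Lipschitz on $W_{r/2}(E)$. We use such Cauchy estimates without comment.

**Lemma 1.** *Let $h:\mathbb H\to\mathbb H$ be univalent, and let $\kappa(w)$ be the hyperbolic norm of $h'(w)$. The hyperbolic gradient satisfies $|\nabla\log\kappa|\le2(1-\kappa)$. If $h$ omits a point at distance $d$ from $h(w)$, then $1-\kappa(w)\ge ce^{-2d}$.*

**Proof.** The first assertion is Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$ for univalent self-maps $a_1z+a_2z^2+\dots$ of the disk. Comparison with the punctured disk gives $\kappa\le t/\sinh t$, where $e^{-t}=\tanh(d/2)$. This proves the second. ◇

**Lemma 2.** *Let $h_i$ be univalent on $D(x_i,\rho_i)$, with $h_i(x_i)=x_{i+1}$. Let $z_{i+1}=h_i(z_i)$ be a second orbit, with $\sum_{i<j}|z_i-x_i|/\rho_i\le c$. Then $h_{j-1}\circ\dots\circ h_0$ is defined and univalent on $D(x_0,2|z_0-x_0|)$. Its derivative there is comparable to $|z_j-x_j|/|z_0-x_0|$.*

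**Proof.** Use induction on $j$ and the estimate $|h_i'(z)/h_i'(x_i)-1|\le C|z-x_i|/\rho_i$ on $D(x_i,\rho_i/2)$. ◇

**Theorem (Dudko–Lyubich [DL]).** *There is $K$ such that, for every noble $\alpha$, $\Lambda$ is contained in a closed $K$-quasidisk $\widehat Z$ with $v\in\partial\widehat Z$.*

Here $\widehat Z$ is the pseudo-Siegel disk $\widehat Z^{-1}$ of [DL]; see also [DLZ], Theorem A. It is obtained from $\Lambda$ by filling fjords. By construction the fjords of every level stay away from the critical value, which therefore remains on the boundary.

Take a $K$-quasiconformal map of the plane sending the closed unit disk to $\widehat Z$ and $1$ to $v$. The image $\beta$ of $[1,\infty)$ is a quasi-arc from $v$ to $\infty$, and
$$\operatorname{dist}(z,\Lambda)\ge c|z-v|\qquad(z\in\beta).\tag2$$
The existence of this arc is all that we use from [DL].

The set $f^{-1}(\beta)$ consists of two arcs $\beta^\pm$ from $0$ to $\infty$, on which $\operatorname{dist}(z,\Lambda)\ge c|z|$. They cut the plane into two domains $\Pi\supset\Lambda\setminus\{0\}$ and $-\Pi$, and $f$ is injective on each.

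Normalize $\Phi_\Lambda(0)=0$, and let $t_j$ be the external coordinate of $c_j$. On bounded sets, the hyperbolic metric of $\mathbb C\setminus\Lambda$ is comparable to $|dz|/\operatorname{dist}(z,\Lambda)$. So, near their endpoints, the three arcs are uniform quasi-geodesics: each dyadic scale takes a piece of bounded hyperbolic diameter. By the Morse lemma, $\beta$ stays at bounded distance from the vertical geodesic ending at $t_1$, and $\beta^\pm$ from the one ending at $0$.

Fix a small absolute constant $\omega>0$ and put
$$S=\Phi_\Lambda(\{y\ge\omega|x|\}).$$
This closed sector contains $\beta^\pm$, hence $-\overline\Pi$ and $-\Lambda$. Its points with $|z|\le5$ are at bounded hyperbolic distance from $\beta^+$. Therefore they satisfy
$$\operatorname{dist}(z,\Lambda)\ge c|z|,\qquad |z|\le CG_\Lambda(z)^\theta,\tag3$$
and two of them with the same modulus have comparable $G_\Lambda$. In particular $G_\Lambda(-\xi)\ge c$. In the same way, $|z-v|\le CG_\Lambda(z)^\theta$ on $\beta$ near $v$.

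### b) Returns to the critical point.

Let $T=\Phi_\Lambda^{-1}\circ f\circ\Phi_\Lambda$ be the circle homeomorphism induced by $f$.

**Lemma 3.** *The restriction of $T^{-1}$ to $(t_1,t_1+2\pi)$ extends univalently to the plane slit along the rest of $\mathbb R$. The map $T$ is uniformly quasisymmetric. Moreover*
$$T'(x)\le C\frac{|T(I)|}{|I|}\quad(x\in I),\qquad \frac{|T(x)-t_1|}{|T(x')-t_1|}\le C\Big|\frac x{x'}\Big|^{1+\theta}\quad(0<|x|\le|x'|\le\pi),$$
*where $I$ is any interval.*

**Proof.** The map $f:\mathbb C\setminus(\Lambda\cup-\Lambda)\to\mathbb C\setminus\Lambda$ is a covering of punctured disks. The inclusion of the first in the second is an isomorphism on fundamental groups. So $f^{-1}$ lifts to univalent self-maps of $\mathbb H$, which omit the lifts of $-\Lambda$. Let $h_+$ and $h_-$ be the lifts that extend $T^{-1}$ to the right and to the left of $t_1$. By reflection they are univalent on slit planes, where they omit $0$.

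Let $w$ be a point of $\beta$ at a small height $y$. The points $h_\pm(w)$ lie on $\beta^+\cup\beta^-$ and represent points of equal modulus. So $|h_\pm(w)|$ and $\operatorname{Im}h_\pm(w)$ are all comparable to one number $s(y)$. The points $w$, $\bar w$ and $t_1\pm y$ are at bounded distance in the slit plane. Koebe's theorem gives
$$|T^{-1}(t_1\pm y)|\asymp y\,(T^{-1})'(t_1\pm y)\asymp s(y).$$
It also gives $(T^{-1})'\asymp1$ at a definite distance from $t_1$. Quasisymmetry follows.

The set $-\Lambda\subset S$ is connected and contains $0$ and $-\xi$. So it passes at bounded distance from $h_+(t_1+iy)$ for all $y\le1$. By Lemma 1, $h_+$ contracts this vertical segment by a definite factor. Hence $s(y')/s(y)\le C(y'/y)^{1-\theta}$ for $y\le y'$, which is the last inequality.

Finally, $T'(x)\asymp|T(x)-t_1|/|x|$ is comparable to an increasing doubling function of $|x|$. This gives the first inequality. ◇

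**Lemma 4.** *For $k\ge2$, $0<|j|\le k$ and every arc $J$,*
$$|t_j|\ge k^{-C},\qquad |T^j(J)|\le k^C|J|^\theta.$$

**Proof.** We work with lifts. Put $p_{-1}=1$, $q_{-1}=0$ and $T_l=T^{q_l}-2\pi p_l$. An *interval of level $l$* has endpoints $x$ and $T_l(x)$. We denote its length by $\Delta_l(x)$.

(i) Consider the cross-ratio $\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}$ of an increasing quadruple. If the quadruple spans no critical point, $T$ does not increase it, by the Schwarz lemma in the slit plane. In all cases $T$ multiplies it by at most $C$, by Lemma 3. So Świątek's cross-ratio inequality holds with uniform constants. The Herman–Świątek theorem ([Sw], [Pe]) then gives
$$\Delta_l(T_lx)\asymp\Delta_l(x)\quad\text{for all }l\text{ and }x.$$
Consequently $\Delta_l$ varies by a bounded factor on each interval of level $l$.

(ii) Let $U$ be a union of at most four consecutive intervals of level $l$, and let $0\le j\le q_{l+1}$. Add one more interval on each side. The first $j$ images of the enlarged interval meet the critical point a bounded number of times. Between these times, Koebe's theorem and (i) bound the distortion on the images of $U$. At these times we use Lemma 3. Hence $T^j|_U$ is uniformly quasisymmetric, with derivative at most $C|T^j(U)|/|U|$. In particular $\Delta_l$ is $C$-Lipschitz, by the same statement at level $l-1$.

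(iii) Let $L=\Delta_{l-1}(0)$. By (ii) and Lemma 3,
$$|T_l(x)-T_l(0)|\le CL(|x|/L)^{1+\theta}\qquad(|x|\le cL).$$
Since $T_l$ has no fixed point, $\Delta_l(0)\ge cL$. The opposite inequality follows from (i). Transporting by (ii), we get
$$\Delta_l(t_j)\asymp\Delta_{l-1}(t_j)\qquad(|j|\le q_l).$$

(iv) Fix $|j|\le q_l$ and now let $L=\Delta_{l-1}(t_j)$. The points $T_l^i(t_j)$, $|i|\le q_{l+1}/q_l$, lie within two intervals of level $l-1$ of $t_j$. We claim that in this region
$$|\Delta_l'|\le C\sqrt{\Delta_l/L}.$$
This is clear where $\Delta_l\ge cL$. A point where $\Delta_l$ is much smaller than $L$ is at distance at least $cL$ from the critical points of $T_l$, by (iii) and the Lipschitz bound. On a neighborhood of size $cL$ of such a point, (ii) and Koebe's theorem give $|\Delta_l''|\le C/L$. The claim follows because $\Delta_l>0$.

Thus $(L/\Delta_l)^{1/2}$ changes by at most $C$ from $x$ to $T_l(x)$, and
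$$\Delta_l(t_{j+iq_l})\ge c\,(1+|i|)^{-2}\Delta_{l-1}(t_j).$$

(v) Choose $l$ with $q_l\le k<q_{l+1}$, so that $l\le C\log k$. For $|j|\le k$, divide $|j|$ successively by $q_l,\dots,q_0$. The quotients $i_l,\dots,i_0$ satisfy $\prod(1+i_\nu)\le2^{l+1}k$. By (iv), $\Delta_l(t_j)\ge k^{-C}$. In particular $|t_j|\ge c\Delta_l(0)\ge k^{-C}$ for $j\neq0$.

For $0<j\le k$, the critical points of $T^j$ cut the circle into $j$ arcs. Each arc contains an interval of level $l$ at each of its ends. These end intervals and their images have length at least $k^{-C}$, and $T^j$ is uniformly quasisymmetric on them. On the rest of the arc, Koebe's theorem for the inverse gives $k^{-C}\le(T^j)'\le k^C$. Summing over the pieces gives the Hölder estimate for $T^j$ and $T^{-j}$. ◇

Closeness in the plane does not imply closeness in the external coordinate. We therefore need a second estimate.

**Lemma 5.** *For $k\ge2$ and $0<|j|\le k$ we have $|c_j|\ge k^{-C}$.*

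**Proof.** Write $D_r=D(0,r)$. Let $\nu(r)$ be the least $j\ge1$ such that $f^j(\Lambda\cap D_r)$ meets $D_r$. It suffices to find an absolute $M$ such that $\nu(r')\ge2\nu(r)$ for $r\le1/2$ and $r'=M^{-5}r$.

Suppose that $z\in\Lambda\cap D_{r'}$ and $f^j(z)\in D_{r'}$, with $1\le j<2\nu(r)$. At most one of the critical values $c_1,\dots,c_j$ lies in $D_r$. Choose $s\in\{r/M,r/M^4\}$ so that none lies in $D_{Ms}\setminus D_{s/M}$. Let $V_i\subset V_i'$ be the components containing $f^i(z)$ of the preimages of $D_s\subset D_{Ms}$ under $f^{j-i}$.

The map $f^j:V_0'\to D_{Ms}$ has degree at most two. So the annuli $V_i'\setminus\overline{V_i}$ have modulus at least $c\log M$. For $i\ge1$ there are two cases.

- If $v\in V_i$, then $V_{i-1}=f^{-1}(V_i)$.
- Otherwise $v\notin V_i'$. Then $V_i$ is small compared with its distance to $v$, and it meets $\Lambda$. By (2) it misses $\beta$, so $V_{i-1}=\Pi\cap f^{-1}(V_i)$.

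In both cases $V_{i-1}\supset\Lambda\cap f^{-1}(V_i)$. Hence $V_0\supset\Lambda\cap f^{-j}(D_s)$.

The curve $\partial\Lambda$ crosses $D_s\setminus\overline D_{s/2}$ and carries an invariant probability measure of full support. So $V_0\not\subset D_{s/2}$, and $\operatorname{diam}V_0\ge s/3$. On $V'_0$, the map $f^j$ is either univalent or a constant plus the square of a univalent map. Koebe's theorem gives $V_0\supset D(z,cs)$, with $c$ independent of $M$.

For $M$ large this disk contains $0$. So the degree is two, and $|f^j(\zeta)-c_j|\le C|\zeta|^2/s$ for $|\zeta|\le cs/2$. Taking $\zeta=z$ gives $|c_j|\le2r'$. Then $f^j(D_{4r'})\subset D_{3r'}$, which is impossible because $0$ is in the Julia set. ◇

### c) Long orbits of perturbed maps.

Let $0<\delta\le1/2$. A *$\delta$-model* consists of the following data:

- a $2$-quasiconformal homeomorphism $X$ of $\mathbb C$, holomorphic on $Z$, with $|X-\mathrm{id}|\le1/100$ on $\Lambda$;
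- a holomorphic map $\psi$ on $W_\delta(X(\Lambda))$ such that $\psi-\mathrm{id}$, its Lipschitz constant and $\psi''$ are bounded by $1/100$.

We require that the map $g=\psi^2+X(v)$ satisfies $g\circ X=X\circ f$ on $\Lambda$. Here $\psi^2$ is the square of $\psi$, while $g^j$ denotes an iterate. We write $G$ and $W_r$ for the objects attached to $X(\Lambda)$. The map $f$ is itself a model.

**Proposition 6.** *There is an absolute $C_0$ with the following property. Let $g$ be a $\delta$-model, $k\ge2$ and $A\ge(k/\delta)^{C_0}$. For $0\le j\le k$, the iterate $g^j$ maps $W_{1/A}$ into $W_{\delta/2}$. On $W_{1/A}$,*
$$G\circ g^j\le AG,\qquad |(g^j)'|\ge G^{C_0}.$$
*Moreover $|(g^j)'(X(v))|\ge1/A$.*

**Proof.** *Step 1: the circle map.* Give $X(0)$ the external coordinate $0$. Define the circle map $T_g$ and the sector $S_g$ as we did for $f$. In external coordinates, after reflection, $X$ is a $2$-quasiconformal map of the cylinder. Hence $T_g$ is uniformly quasisymmetric and satisfies Lemma 4. For the same reason, $|z-X(0)|\le CG(z)^\theta$ on $S_g\cap W_1$.

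The map $\psi$ extends to a bi-Lipschitz map of the plane. So it induces a uniformly quasisymmetric map of the cylinder, holomorphic for $|y|<\delta$. The quadratic map from $\psi(X(\Lambda))$ to $X(\Lambda)$ then induces a uniformly quasisymmetric circle map, whose inverse extends to a slit plane as in Lemma 3. By Koebe's theorem, if $\omega$ was chosen small enough, $T_g$ extends univalently to every disk $D(x,4\omega\min(|x|,\delta))$. It represents $g$ on the upper half of this disk.

*Step 2: orbits outside the sector.* Let $0<G(z)\le(\delta/k)^C$ and $j\le k$. We claim that if $z,\dots,g^{j-1}(z)\notin S_g$, then
$$G(z)^{C}\le G(g^jz)\le G(z)^\theta,\qquad |(g^j)'(z)|\ge G(z)^{C}.\tag4$$

By Lemma 4 there is $\rho=k^{-C}$ such that a real orbit starting in $[-3\rho,3\rho]$ avoids $[-\rho,\rho]$ during the next $k$ steps. Let $w=x+iy$ represent $z$, and let $w_i$ represent $g^i(z)$. Until the orbit of $x$ enters $[-\rho,\rho]$, Lemma 2 applies to the real orbits of $x$ and $x+y$. It gives
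$$\operatorname{Im}w_i\asymp|w_i-T_g^i(x)|\asymp y\,|(T_g^i)'(w)|\asymp|T_g^i([x,x+y])|.$$

Suppose that the orbit of $x$ enters $[-\rho,\rho]$ at a time $i<j$. Then $\operatorname{Im}w_i<\omega|\operatorname{Re}w_i|$. So the next step is controlled in the same way, by Koebe's theorem in the disk of Step 1 centered at $\operatorname{Re}w_i$. After it, $\operatorname{Re}w_{i+1}\in T_g([-3\rho,3\rho])$, and Lemma 2 applies again up to time $j$.

In each of these three stretches, Lemma 4 bounds the lengths from both sides. Together with (1), this proves (4).

*Step 3: the critical orbit of $f$.* Let $s$ be the largest radius such that $f^i(D(v,s))$ misses $S$ for $0\le i\le k$. We show that $s\ge k^{-C}$. There are $z$ with $|z-v|=s$ and a first time $i\le k$ with $f^i(z)\in S$. Put $r=\min_{0<|j|\le k+1}|c_j|$. By Lemma 5, $r\ge k^{-C}$.

If $|f^i(z)|\ge cr$, then (3) and (4) give $G_\Lambda(z)\ge k^{-C}$. So $s\ge k^{-C}$ by (1).

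Otherwise, pull $D(0,r)$ back univalently along the orbit of $z$. None of the pull-backs contains $v$. So, for $c$ small, the pull-backs $U_l\ni f^l(z)$ of $D(0,cr)$ are small compared with their distance to $v$.

We check by descending induction that $c_{l-i}\in U_l$. If $U_{l+1}$ meets $\Lambda$, it misses $\beta$ by (2). Then $U_l\subset\Pi$, because $f^l(z)\notin S$, and the induction continues. Thus $c_{-i}\in U_0$, and
$$2s\ge|c_{-i}-v|=|c_{-i-1}|^2\ge r^2.$$

For $j\le k$, the map $f^j$ is univalent on $D(v,s)$ and omits $0$. So $|(f^j)'(v)|\le k^C$. Applying (4) to a point of $\beta$ at distance $k^{-C}$ from $v$, and then Koebe's theorem, we also get $|(f^j)'(v)|\ge k^{-C}$.

*Step 4: the critical orbit of $g$.* By Lemma 5, $g$ is univalent on the disks $D(X(c_i),\delta^2k^{-C})$, $1\le i\le k$. Choose $z\in\Lambda$ with $|X(z)-X(v)|=(\delta/k)^C$, for a large $C$. By Step 3 and the Hölder continuity of $X^{\pm1}$, Lemma 2 applies to the orbits of $X(v)$ and $X(z)$.

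We obtain a disk $D$ of center $X(v)$ and radius $(\delta/k)^C$ on which the maps $g^j$, $j\le k$, take values in $W_{\delta/2}$. Their derivatives on $D$ are at least $(\delta/k)^{C'}$, with $C'$ absolute.

*Step 5.* Let $0<G(z)<1/A$. Estimate (4) holds up to the first time $i$ with $g^i(z)\in S_g$, if there is one. At that time
$$G(z)^C\le|g^i(z)-X(0)|\le G(z)^\theta.$$
So $|g'(g^iz)|\ge G(z)^{C}$ and $g^{i+1}(z)\in D$. Step 4 controls the rest of the orbit. This proves the inclusion and the lower bounds.

Finally, $G\circ g^j$ is subharmonic, at most $1$ on $W_{1/A}$, and zero on $X(\Lambda)$. So it is at most $AG$. ◇

### d) Persistence of the closed Siegel disk in one variable.

A *marking* is a continuous injection $\Lambda\to\mathbb C$ that is holomorphic on $Z$. Put $X_0=Y_0=\mathrm{id}$. We consider radii $r_j$ with $r_1\le c$ and $r_{j+1}\le r_j/2$, holomorphic maps $\chi_j$, and markings $X_j,Y_j$, subject to
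$$|\chi_j-\mathrm{id}|\le r_j^{C_1}\quad\text{on }W_{r_j}(X_{j-1}(\Lambda)),\tag5$$
$$Y_j^2=X_j\circ f-X_j(v),\quad X_j=\chi_j\circ\dots\circ\chi_1\circ Y_j,\quad |X_j-X_{j-1}|,\ |Y_j-Y_{j-1}|\le r_j^5.\tag6$$

**Proposition 7.** *Let $C_1$ be a large absolute constant. Assume (5) for $j\le m$ and (6) for $j<m$. Then there are markings $X_m,Y_m$ satisfying (6). Moreover $X_m\circ X_{m-1}^{-1}$ extends to a quasiconformal map of $\mathbb C$ whose Beltrami coefficient is at most $r_m$.*

**Proof.** Write $r=r_m$. For $|s|<1/r$ let $\chi_{m,s}=\mathrm{id}+s(\chi_m-\mathrm{id})$. The pull-back of a marking $X$ is
$$\Sigma_sX=\chi_{m,s}\circ\chi_{m-1}\circ\dots\circ\chi_1\circ Y,\qquad Y^2=X\circ f-X(v).$$
Note that $Y$ is injective and that $\Sigma_0X_{m-1}=X_{m-1}$. We prove by induction on $J$ that
$$X[s_1,\dots,s_J]=\Sigma_{s_1}\cdots\Sigma_{s_J}X_{m-1}$$
is a marking, depends holomorphically on the $s_i$, and satisfies
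$$\sum_{i=1}^J\big|\partial_{s_i}X[s_1,\dots,s_J](\zeta)\big|\le r^{13}\qquad(\zeta\in\Lambda).\tag7$$

Assume this for shorter words. Their markings are within $r^{12}$ of $X_{m-1}$. The square roots $Y$, chosen by continuity from $Y_{m-1}$, are then within $r^5$ of $Y_{m-1}$. By (6), each intermediate marking $\chi_{j-1}\circ\dots\circ\chi_1\circ Y$ is within $4r_j^5$ of $X_{j-1}$. By (1), $\chi_j$ is defined on the neighborhood $W_{r_j/2}$ of its image. So the word of length $J$ defines a marking, and it remains to prove (7).

*The chain rule.* At a marking $X$, encode a linear form $\dot X\mapsto\sum\mu_\nu\dot X(\zeta_\nu)$ by the quadratic differential
$$q=\sum_\nu\frac{\mu_\nu\,dz^2}{z-X(\zeta_\nu)}.$$
The chain rule transports such forms by two operations.

(A) If $X''=\chi\circ X'$, a differential $q$ at $X''$ becomes, at $X'$,
$$\hat q=\sum_\nu\frac{\mu_\nu\chi'(z_\nu)\,dz^2}{z-z_\nu},\qquad z_\nu=X'(\zeta_\nu).$$

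(B) If $Y^2=X\circ f-X(v)$, a differential $q$ at $Y$ becomes, at $X$, its push-forward by $P(z)=z^2+X(v)$. Indeed $2Y\dot Y=\dot X\circ f-\dot X(v)$, and for $a\ne0$
$$P_*\frac{dz^2}{z-a}=\frac1{2a}\Big(\frac1{z-P(a)}-\frac1{z-X(v)}\Big)dz^2.$$
For $a=0$ the push-forward vanishes, in agreement with $Y(0)=0$.

*Majorants.* Fix a large absolute $y_0$. For all our markings, $\overline D(0,5)$ lies in $\{G<y_0-1\}$, and
$$P^{-1}\{G_{X(\Lambda)}\le y_0\}\subset\{G_{Y(\Lambda)}\le y_0-1\}.$$
A *majorant of $q$ with excess $\tau\in[0,1]$* is a positive area form $\rho=\sigma\,dx\,dy/y^2$ on $\{0<y\le y_0\}$, of finite mass, such that
$$|q|\le\rho\ \text{ on }\overline D(0,5)\setminus X(\Lambda),\qquad |\nabla\log\sigma|\le L+\tau y^2.$$
The gradient is hyperbolic. We choose the absolute constant $L\ge5$, using Koebe's theorem, so that the forms $|dz|^2$ and $|dz|^2/|z-a|$, $a\in X(\Lambda)$, satisfy the gradient bound with $\tau=0$. The gradient bound is stable under sums.

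Put $\sigma_*=\max_{y=y_0}\sigma$. Then $\sigma\le C\sigma_*y^{-L}$. Let $\phi$ be holomorphic on $W_t(X(\Lambda))$, with $t\le1/2$. Integrating $\phi q$ over the curve $G=t/2$ gives
$$\Big|\sum\mu_\nu\phi(X(\zeta_\nu))\Big|\le t^{-C}\sigma_*\sup|\phi|.\tag8$$

*Effect of (A).* Let $\chi$ be one of $\chi_1,\dots,\chi_{m-1},\chi_{m,s}$, and let $t$ be its radius. We write $\epsilon$ for any quantity $t^{C_1-C}$, with $C$ independent of $C_1$. Put $E'=X'(\Lambda)$ and $E''=\chi(E')$.

Extend $\chi-\mathrm{id}$ from $W_{t/4}(E')$ to the plane, with size and Lipschitz constant at most $\epsilon$. In external coordinates the extended map is a $(1+\epsilon)$-quasiconformal self-map $h$ of the half-cylinder. After translating the coordinate of $E'$, we have $|h-\mathrm{id}|\le\epsilon$ for $y\le y_0$. By reflection, $h$ is holomorphic for $|y|<t/4$.

Using a cut-off in $y$, we get a diffeomorphism $\tilde h$ that equals $h$ for $y\le t/32$, equals the identity for $y\ge t/16$, and is $\epsilon$-close to the identity in $C^2$. Let $\mathcal J$ be its hyperbolic Jacobian. In the hyperbolic metric,
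$$\|D\tilde h\|\le1+\epsilon y^2,\qquad|\nabla\log\mathcal J|\le\epsilon y^2.$$
This is clear for $y\ge t/32$. For smaller $y$ it follows from
$$\|D\tilde h\|^2=\mathcal J=\frac{h'(w)h'(\bar w)(w-\bar w)^2}{(h(w)-h(\bar w))^2},$$
whose logarithm is holomorphic in $(w,\bar w)$ and vanishes to second order on the diagonal.

We claim that
$$\hat\rho=\tilde h^*\rho+\epsilon\sigma_*|dz|^2$$
is a majorant of $\hat q$. For $z\in W_{t/32}(E')$, the coefficient of $\hat q-\chi^*q$ is $\sum\mu_\nu \mathcal K(z,z_\nu)$, where
$$\mathcal K(z,a)=\frac{\chi'(a)}{z-a}-\frac{\chi'(z)^2}{\chi(z)-\chi(a)}.$$
The poles cancel. By the maximum principle $|\mathcal K|\le\epsilon$ on $W_{t/8}(E')^2$. So (8) gives $|\hat q-\chi^*q|\le\epsilon\sigma_*|dz|^2$, while $|\chi^*q|\le\tilde h^*\rho$.

On the rest of $\overline D(0,5)$, (8) gives $|\hat q-q|\le\epsilon\sigma_*|dz|^2$. There the two external coordinates are $\epsilon$-close in $C^1$. So the Euclidean densities of $\rho$ and $\tilde h^*\rho$, which are at most $t^{-C}\sigma_*$, have ratio within $\epsilon$ of $1$. This proves the claim.

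Thus (A) increases the excess by at most $\epsilon$. It increases the mass and $\sigma_*$ by at most $\epsilon\sigma_*$, and it does not decrease $\sigma$ for $y\ge y_0-1$. For $C_1$ large, the sum of these $\epsilon$ over the $m$ maps is as small as we wish.

*Effect of (B).* The density of $P_*\rho$ is $\sum(\sigma\circ h)\kappa^2$. Here $h$ runs over the two inverse branches, lifted to univalent self-maps of $\mathbb H$ as in Lemma 3, and $\kappa$ is as in Lemma 1.

These branches omit $-Y(\xi)$, whose height is at least $c$ by (1) and (3). So Lemma 1 gives $1-\kappa\ge cy^2$, where $y=\operatorname{Im}h$. If the excess $\tau$ is small, the logarithmic gradient of each term is at most
$$\kappa(L+\tau y^2)+4(1-\kappa)\le\kappa L+5(1-\kappa)\le L.$$
So $P_*\rho$ is a majorant of $P_*q$ *with excess zero*. The mass carried by $\{y_0-1<y\le y_0\}$ is lost, and this mass is at least $c\sigma_*$.

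*Proof of (7).* Start with $q_1=dz^2/(z-X[s_1,\dots,s_J](\zeta))$ and $\rho_1=|q_1|$. The mass of $\rho_1$ is at most $C$. Transport them through $\Sigma_{s_1},\Sigma_{s_2},\dots$. We get differentials $q_i$ with majorants $\rho_i$ of excess zero, and
$$\operatorname{mass}\rho_{i+1}\le\operatorname{mass}\rho_i-c\,\sigma_{*,i}.$$
Hence $\sum_i\sigma_{*,i}\le C$.

The $i$-th derivative in (7) is the form $q_i$ evaluated on $(\chi_m-\mathrm{id})\circ\chi_{m,s_i}^{-1}$. By (8) it is at most $r^{C_1-C}\sigma_{*,i}$. This proves (7).

*The fixed point.* Let $X^J=X[1-\frac1J,1-\frac2J,\dots,0]$. A final zero can be dropped from a word, so $\Sigma_1X^J=X[1,1-\frac1J,\dots,\frac1J]$. By (7),
$$|\Sigma_1X^J-X^J|\le1/J.$$
Multiplying all the entries by $s$, $|s|<1/r$, defines a holomorphic motion of $X_{m-1}(\Lambda)$. By [Sl], $X^J\circ X_{m-1}^{-1}$ has a quasiconformal extension with Beltrami coefficient at most $r$. So a subsequence of the $X^J$ converges to a marking $X_m$. The square roots converge too, because the $\chi_j$ are bi-Lipschitz. The limits satisfy (6). ◇

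### e) Elimination of the delay.

An *equation $(p,R)$ of delay $k\ge1$* on an open set $W$ is a recurrence
$$x_{i+1}=p(x_i)+R(x_i,\dots,x_{i-k}),$$
with $p$ holomorphic on $W$ and $R$ holomorphic on $W^{k+1}$. The *defect* of a sequence $(x_i)_{i\in\mathbb Z}$ in $W$ is the supremum of the modulus of the difference between the two sides.

**Lemma 8.** *There is an absolute $C_2$ with the following property. Let $g$ be a $\delta$-model, and let $A$ be as in Proposition 6 for $k+1$ iterates. Let $r\le1/(4A)$ and $s_\nu=r/(4A)^\nu$. Let $(p,R)$ have delay $k$ on $W_r$, with*
$$|p-g|\le r^{C_2},\qquad|R|\le\eta\le r^{C_2}.$$
*Then on $W_{s_4}$ there are a holomorphic function $\phi$ and an equation $(\tilde p,\tilde R)$ of delay $3k$ such that*
$$|\phi|,\ \operatorname{Lip}\phi,\ |\tilde p-p|\le r^{-C}\eta,\qquad|\tilde R|\le r^{-C}\eta^2.$$
*For every sequence $(y_i)$ in $W_{s_4}$, its defect for $(\tilde p,\tilde R)$ and the defect of $x_i=y_i+\phi(y_{i-k})$ for $(p,R)$ are within a factor $2$ of each other.*

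**Proof.** The constants $C$ below do not depend on $C_2$. Note that $k\le1/r$ and $s_\nu\ge r^{\nu+1}$.

*The iterates of $p$.* The maps $g^j$, $j\le k+1$, are $r^{-C}$-Lipschitz on $W_{2r}$. A telescoping sum gives $|p^j-g^j|\le r^{C_2-C}$ on $W_{2s_1}$. Hence
$$p^j(W_{2s_{\nu+1}})\subset W_{2s_\nu/3}\qquad(0\le\nu\le3).$$
The same argument applies to pseudo-orbits of $p$ of length at most $k+1$ that start in $W_{s_2}$: small errors are amplified by at most $r^{-C}$.

Let $0\le j\le k$. By Proposition 6, the function $g'\circ g^j=(g^{j+1})'/(g^j)'$ has modulus at least $r^C$ on $\partial W_{s_1}$. Its only zero inside is the simple zero $X(c_{-j})$. The maximum principle gives
$$|g'(g^jz)|\ge r^C|z-X(c_{-j})|\qquad(z\in W_{s_1}).$$
In particular $|(g^j)'(X(c_{-j}))|\ge r^C$. By Rouché's theorem, $p'\circ p^j$ has exactly one zero $z_j$ in $W_{s_1}$. It lies within $r^{C_2-C}$ of $X(c_{-j})$. By uniqueness, $p(z_j)=z_{j-1}$ for $j\ge1$.

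The function $B_j=(p^{k+1})'/(p'\circ p^j)$ is holomorphic and bounded by $r^{-C}$ on $W_{s_1}$. It vanishes at $z_i$ for $i\ne j$. Its value at $z_j$ is close to $(g^j)'(X(c_{-j}))\,(g^{k-j})'(X(v))$, so its modulus is at least $r^C$. We can therefore interpolate arbitrary values at $z_0,\dots,z_k$, losing a factor $r^{-C}$.

*The linearized equation.* Put
$$R_*(z)=R(p^kz,\dots,pz,z),\qquad\mathcal L\phi=\phi\circ p-(p'\circ p^k)\,\phi.$$
We solve
$$R_*=\mathcal L\phi+\gamma\circ p^k.\tag9$$

First interpolate a function $\phi_0$ with the values
$$\phi_0(z_k)=0,\qquad\phi_0(z_{j-1})=R_*(z_j)+p'(p^{k-j}z_0)\,\phi_0(z_j)\quad(1\le j\le k).$$
The products arising from this recursion are derivatives of iterates along the orbit of $z_0$. So $|\phi_0|\le r^{-C}\eta$.

The function $R_*-\mathcal L\phi_0$ vanishes at $z_1,\dots,z_k$. These are the zeros of $(p^k)'\circ p$, and they are simple. Hence
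$$\gamma=\frac{R_*-\mathcal L\phi_0}{(p^k)'\circ p}$$
is holomorphic on $W_{s_2}$. By Proposition 6, the denominator has modulus at least $r^C$ on $\partial W_{s_2}$. So $|\gamma|\le r^{-C}\eta$.

Let $\phi_1$ be the derivative at $t=0$ of the $k$-th iterate of $p+t\gamma$. It is bounded by $r^{-C}\eta$ on $W_{2s_3}$. The map $p+t\gamma$ commutes with its $k$-th iterate. Differentiating this relation gives
$$((p^k)'\circ p)\,\gamma=\gamma\circ p^k-\mathcal L\phi_1.$$
So $\phi=\phi_0-\phi_1$ solves (9) on $W_{s_4}$.

*The new equation.* Put $\tilde p=p+\gamma$. The substitution $x_i=y_i+\phi(y_{i-k})$ turns $(p,R)$, with the same defect, into an equation $(\tilde p,R')$ of delay $2k$. Here
$$R'(y_0,\dots,y_{-2k})=p(x_0)-p(y_0)+R(x_0,\dots,x_{-k})-\phi(y_{1-k})-\gamma(y_0).$$
On $W_{s_3}^{2k+1}$, the size and the Lipschitz constant of $R'$ are at most $r^{-C}\eta$.

Given $y_0,\dots,y_{-3k}\in W_{s_4}$, put $\hat y_i=y_i$ for $i\le-k$. Compute $\hat y_{1-k},\dots,\hat y_0$ from the equation $(\tilde p,R')$, and define
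$$\tilde R(y_0,\dots,y_{-3k})=R'(\hat y_0,\dots,\hat y_{-2k}).$$
The computed points form a pseudo-orbit of $p$. So they stay within $r^{-C}\eta$ of the orbit of $z=y_{-k}$. Up to an error $r^{-C}\eta^2$, the value of $\tilde R$ is therefore
$$p'(p^kz)\phi(z)+R_*(z)-\phi(pz)-\gamma(p^kz).$$
This vanishes by (9).

Finally, let a sequence $y$ have defect $d$ for $(\tilde p,R')$. We claim that $\max|y_i-\hat y_i|\le r^{-C}d$. This is trivial unless $d$ is smaller than a large power of $r$. In that case both sequences follow the orbit of $z$. Their differences $\Delta_i$ satisfy, for $-k\le i<0$,
$$|\Delta_{i+1}-p'(p^{i+k}z)\Delta_i|\le d+r^{-C}(d+\eta)\max|\Delta_j|.$$
Since $\Delta_{-k}=0$, the claim follows by summation. Hence $|R'-\tilde R|\le r^{-C}\eta d\le d/2$ along $y$. ◇

We say that an equation *has multiplier $\lambda$ at $\zeta$* if the sequences $(\zeta+t\lambda^i)$ have defect $O(t^2)$ as $t\to0$. For a function $u$ on $\Lambda$, put
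$$\|u\|_{z,z'}=\sup_{i\ge0}\frac{|u(f^{-i}z)-u(f^{-i}z')|}{1+i}.$$

**Proposition 9.** *For every $k_0\ge1$ there is $\eta_0>0$, independent of $\alpha$, with the following property. Let $(f,R)$ be an equation of delay $k_0$ on $D(0,4)$, with $|R|\le\eta_0$ and multiplier $\lambda$ at $\xi$.*

*Then there are a $2$-quasiconformal map $X$ of $\mathbb C$ and a continuous function $u$ on $\Lambda$, both holomorphic on $Z$ and within $1/100$ of the identity on $\Lambda$, such that $u(\xi)=\xi$ and $(u(f^iz))_{i\in\mathbb Z}$ is a solution for every $z\in\Lambda$. Moreover, for $z,z'\in\Lambda$,*
$$\tfrac12\|X\|_{z,z'}\le\|u\|_{z,z'}\le2\|X\|_{z,z'},\tag{10}$$
$$|X(fz)-X(v)|\le2|X(z)-X(0)|^2.\tag{11}$$

**Proof.** Put $C_3=2C_0+2$. Choose $N$ such that $(3/2)^N\ge2Q$, where $Q=C_3(4N+2)$. Then choose $M$ large, and finally $\delta_0$ small. Put
$$\delta_m=\delta_0^{Q^m},\qquad\eta_m=\delta_m^M,\qquad k_m=3^{Nm}k_0.$$
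We may assume that $k_{m+1}+1\le1/\delta_m$ for all $m$.

We construct $\delta_m$-models $(X_m,\psi_m,g_m)$ and equations $(g_m,R_m)$ of delay $k_m$ on $W_{\delta_m}(X_m(\Lambda))$. They will have $|R_m|\le\eta_m$ and multiplier $\lambda$ at $X_m(\xi)$. The markings will satisfy (5) and (6), with $\psi_j\circ\chi_j=\psi_{j-1}$. We start from $(f,R)$. Assume that stage $m$ is complete.

*Newton steps.* Apply Lemma 8 $N$ times, always with the model $g_m$ and $4A=\delta_m^{-C_3}$, starting from the radius $\delta_m^{C_3}$. Call the final radius
$$4r=\delta_m^{C_3(4N+1)}.$$
For $M$ large, all the loss factors are at most $\eta_m^{-1/2}$. So each step replaces the bound $\eta$ by $\eta^{3/2}$, and the hypotheses of the lemma persist. We obtain an equation $(p,R)$ on $W_{4r}$ with
$$|p-g_m|\le2\eta_m^{1/2},\qquad|R|\le\eta_m^{2Q}.$$

The multiplier is preserved. Indeed, if $\zeta'+\phi(\zeta')=\zeta$, the substitution sends $\zeta'+t\lambda^i$ to
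$$\zeta+t(1+\phi'(\zeta')\lambda^{-k})\lambda^i+O(t^2).$$
So $(p,R)$ has multiplier $\lambda$ at a point $\zeta$ within $2\eta_m^{1/2}$ of $X_m(\xi)$. Move an affine function of size $r^{-C}\eta_m^{2Q}$ from $R$ to $p$, so that $p(\zeta)=\zeta$ and $p'(\zeta)=\lambda$. We still have $|R|\le\eta_m^Q=\eta_{m+1}$.

*The new model.* By Rouché's theorem, $p$ has one critical point in the disk $W_{2r}$. If $v'$ is its critical value, this point is the only zero of $p-v'$. So $p=\psi_{m+1}^2+v'$, where $|\psi_{m+1}-\psi_m|\le r^{-C}\eta_m^{1/2}$ by the maximum principle.

The map $\chi_{m+1}=\psi_{m+1}^{-1}\circ\psi_m$ satisfies (5) with $r_{m+1}=r$. Proposition 7 gives a marking $X_{m+1}$ that conjugates $f|_\Lambda$ to $p+X_{m+1}(v)-v'$. In particular
$$p'(X_{m+1}(\xi))=\lambda=p'(\zeta).$$
Both points lie in $D(X_m(\xi),cr^2)$, where $|p''-2|<1$. So they are equal. This point is fixed by both $p$ and $p+X_{m+1}(v)-v'$, and therefore $X_{m+1}(v)=v'$.

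Put $g_{m+1}=p$ and $R_{m+1}=R$. By (1), $W_{\delta_{m+1}}(X_{m+1}(\Lambda))\subset W_r(X_m(\Lambda))$. The changes in $X$, in its dilatation, and in $\psi$ and its derivatives have small sums over $m$. So we have a $\delta_{m+1}$-model, and the induction is complete.

*The limit.* Let $\Theta_m$ be the composition of the first $Nm$ substitutions. For $z\in\Lambda$, the sequence $(X_m(f^iz))$ has defect at most $\eta_m$ for $(g_m,R_m)$. Its image under $\Theta_m$ has the form $(u_m(f^iz))$. This image has defect at most $2^{Nm}\eta_m\to0$ for the original equation. By construction $u_m(\xi)=\xi$.

Each substitution differs from the identity by a map with Lipschitz constant at most $(1+k)\operatorname{Lip}\phi$ in the norm $\sup_{i\ge0}|y_{-i}|/(1+i)$. These constants have a small sum, and so do the sizes of the $\phi$. Hence the $\Theta_m$ are $2$-bi-Lipschitz, and $u_m$ and $X_m$ converge uniformly on $\Lambda$. The limits satisfy (10). Inequality (11) holds for every model, hence in the limit. ◇

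### f) Proof of theorem 1.

Now $\alpha$ is any irrational number. For $\varepsilon_n$ small, the other eigenvalues of $D_0F$ have modulus less than $1/2$. So
$$\|(\lambda^j-D_0F)^{-1}\|=O(|\lambda^j-\lambda|^{-1}),$$
and the formal series $h$ has the same majorant as in one variable. It converges when $\alpha$ is a Bruno number ([Br], [Pos]). We prove the converse.

*Reduction to a recurrence.* Let $\pi$ be the last coordinate, and put
$$\Xi=(\pi\circ F^{n-1},\dots,\pi\circ F,\pi).$$
For $F=F_\alpha$ this is the identity. So, for $\rho_n$ large and $\varepsilon_n$ small, $\Xi$ is a change of coordinates close to the identity on a large polydisk. It conjugates $F$ to a map of the form $z\mapsto(\,\cdot\,,z_1,\dots,z_{n-1})$, close to $F_\alpha$.

After translating the coordinates by $\xi$, the orbits of $F$ become the solutions of an equation $(f,R)$ of delay $n-1$. It has $|R|\le\eta_0/2$ and multiplier $\lambda$ at $\xi$.

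*Passage to all rotation numbers.* Take noble numbers $\alpha_j\to\alpha$ whose closed Siegel disks $\Lambda_j$ converge to a set $\Lambda$. Add to $R$ an affine function of its first variable, tending to $0$, so that the equation for $f_j$ has multiplier $\lambda_j$ at $\xi_j$. Proposition 9 gives maps $X_j$ and $u_j$.

By (3), $|z+z'|\ge c|z-z'|$ for $z,z'\in\Lambda_j$. So the inverses of the maps $f_j|_{\Lambda_j}$ are uniformly $1/2$-Hölder, and $f$ is a homeomorphism of $\Lambda$. The $X_j$ form a compact family. By (10), the $u_j$ are equicontinuous.

Along a subsequence we obtain a quasiconformal map $X$ and a continuous function $u$ on $\Lambda$ that satisfy (10) and (11). The map
$$\Gamma(z)=(u(z),u(f^{-1}z),\dots,u(f^{1-n}z))$$
sends $\xi$ to the fixed point of $F$, and $F\circ\Gamma=\Gamma\circ f$.

We note the following consequence of (10).

$(*)$ *If $\Lambda'\subset\Lambda$, $f(\Lambda')=\Lambda'$, and $F$ is injective on $\Gamma(\Lambda')$, then $\Gamma$ is injective on $\Lambda'$.*

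Indeed, $\Gamma(z)=\Gamma(z')$ then implies $\|u\|_{z,z'}=0$, and so $X(z)=X(z')$.

*Conclusion.* Suppose that $F$ has a Siegel disk. Near the fixed point, $F$ is injective and, in a suitable metric, contracts the distance to this disk. So every full orbit that stays close enough to the fixed point lies in the disk.

Fix a small $s>0$. The largest closed invariant subdisk of $\Lambda_j$ contained in $\overline D(\xi_j,s)$ touches the circle $\partial D(\xi_j,s)$. A Hausdorff limit of these subdisks is a continuum $\Lambda'\subset\Lambda\cap\overline D(\xi,s)$. It contains $\xi$, is not reduced to a point, and satisfies $f(\Lambda')=\Lambda'$.

For $s$ small, $\Gamma(\Lambda')$ lies in the Siegel disk of $F$, and $\Gamma|_{\Lambda'}$ is injective by $(*)$. In the coordinate of this disk, $\Gamma(\Lambda')$ is a non-trivial continuum through the center, invariant under an irrational rotation. So it is a closed round disk.

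By invariance of domain, $\Lambda'$ is a neighborhood of $\xi$. Since it is bounded and invariant, $f$ is linearizable at $\xi$. By Yoccoz's theorem [Yo], $\alpha$ is a Bruno number. ◇

## 3) Proof of theorem 2 and of the corollaries.

### a) Theorem 2.

The construction of $\Gamma$ in subsection 2f) applies to every mother hedgehog, and does not assume the existence of a Siegel disk. If $F$ is injective, apply $(*)$ with $\Lambda'=\Lambda$. ◇

### b) The corollaries.

**Proof of corollary 1.** Translate the fixed point to the origin. The map becomes
$$(x,y)\mapsto\big((\lambda+b/\lambda)x+x^2-by,\ x\big).$$
On the ball of radius $\rho_2$ it is within $C|b|$ of $F_\alpha$. So Theorem 1 gives the necessity of Bruno's condition.

The second eigenvalue $\mu=b/\lambda$ satisfies $0<|\mu|<1$. So there is no resonance, and the only small divisors are $\lambda(\lambda^j-1)$ and $\mu(\lambda^j-1)$. Bruno's theorem [Br] gives the sufficiency. ◇

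**Proof of corollary 2.** The matrix $A$ is conjugate to its companion matrix, which is close to $D_0F_\alpha$. In these coordinates, Theorem 1 applies to all polynomial maps with linear part $A$ that are close to $Az+(z_1^2,0,\dots,0)$. ◇

**Proof of corollary 3.** Choose the $\alpha_j$ with uniformly bounded partial quotients. The $\Lambda_j$ are then uniform quasidisks ([Do], [Pe]). So their limit $\Lambda$ is the closed Siegel disk of $f$, and $X$ and $u$ are holomorphic in its interior.

Let $\varphi:\overline{\mathbb D}\to\Lambda$ be the linearization with $\varphi(1)=0$. By Theorem 2, $h=\Gamma\circ\varphi$ is an embedding of $\overline{\mathbb D}$. It is holomorphic in $\mathbb D$ and conjugates the rotation to $H$. If its first non-constant term has order $l$, then $\lambda^l$ is an eigenvalue at the fixed point, so $l=1$. Thus $h$ parametrizes the Siegel disk of $H$.

It remains to show that $h$ is not Lipschitz on $\overline{\mathbb D}$. This also implies that its radius of convergence is exactly $1$.

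Suppose that $h$ is Lipschitz. Since rotations are isometries, (10) shows that $X\circ\varphi$ is Lipschitz. Then (11) gives
$$|X(\varphi(\lambda t))-X(v)|=O((1-t)^2)\qquad(t\uparrow1).$$
But $X\circ\varphi$ maps $\mathbb D$ conformally onto a bounded quasidisk. For such a map, the distance from the image of $\zeta$ to the boundary is at least a constant times $(1-|\zeta|)^{\gamma}$, for some $\gamma<2$ ([Pom], Chapter 5). Since $X(v)$ is a boundary point, this is a contradiction. ◇
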